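\documentclass[11pt,letterpaper,reqno]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb,bbm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\L{\textup{L}}
\def\dd{\,\textup{d}}
\def\1{\mathbbm{1}}
\def\A{\mathcal{A}}
\def\Q{\mathcal{Q}}

\title[Multiple averages beyond the duality range]{Pointwise convergence of multiple ergodic averages beyond the duality range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine exactly the exponents for which continuous-time multiple averages along $t^{d_1},\dots,t^{d_k}$, with respect to $k$ commuting flows, converge a.e. Apart from trivial endpoints, the condition is that $p_j>1$ and $\sum_j1/p_j<2$. In discrete time, we prove a.e.\@ convergence of the averages along $(n,n^2)$ for two commuting transformations in a range containing $\L^2\times\L^q$ for every $q>1$, and for a single transformation whenever $p,q>1$ and $1/p+1/q<3/2$. Convergence comes from incidence estimates, and divergence from Besicovitch sets.
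\end{abstract}

\maketitle

\section{Introduction}

In this paper we use incidence geometry to find out how much integrability is needed for almost everywhere convergence of multiple polynomial ergodic averages.

Consider a jointly measurable measure-preserving action of $\R^k$ on a probability space $(X,\mathcal F,\mu)$, written as $k$ commuting flows $T_1^s,\dots,T_k^s$. Fix integers $1\le d_1<\dots<d_k$. For $f_j\in\L^{p_j}(X)$ put
\begin{equation}\label{eqn:cont}
A_N(f_1,\dots,f_k)(x):=\frac1N\int_0^N\prod_{j=1}^k f_j\big(T_j^{t^{d_j}}x\big)\dd t.
\end{equation}
In the \emph{duality range} $\sum_j1/p_j\le1$ these integrals exist by H\"older's inequality. Outside of it, even their existence is in doubt. Christ, Durcik, Kova\v{c}, and Roos \cite{CDKR} proved a.e.\@ convergence for $k=2$, $(d_1,d_2)=(1,2)$, and $p_1,p_2>1$ in the duality range. They left open the problem of finding the largest range of exponents in $[1,\infty]^2$. Our first theorem solves this problem for any number of flows. Let $\mathcal I_j$ denote the $\sigma$-algebra of $T_j$-invariant sets.

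\begin{thm}\label{thm:cont}
Let $p_1,\dots,p_k\in[1,\infty]$. Suppose that
\begin{equation}\label{eqn:range}
\sum_{j=1}^k\frac1{p_j}\le1,\qquad\text{or}\qquad \min_jp_j>1\ \text{ and }\ \sum_{j=1}^k\frac1{p_j}<2.
\end{equation}
Then for every action and all $f_j\in\L^{p_j}(X)$ the averages \eqref{eqn:cont} exist and converge to $\prod_j\E(f_j|\mathcal I_j)$ a.e. In the second case of \eqref{eqn:range}, with $1/r=\sum_j1/p_j$,
\begin{equation}\label{eqn:max}
\Big\|\sup_{N>0}|A_N(f_1,\dots,f_k)|\Big\|_{\L^r(X)}\lesssim\prod_{j=1}^k\|f_j\|_{\L^{p_j}(X)}.
\end{equation}
If \eqref{eqn:range} fails, then there are an action and nonnegative $f_j\in\L^{p_j}(X)$ such that, for a.e.\@ $x$, the averages \eqref{eqn:cont} are all finite but have upper limit $\infty$. The same holds for the discrete averages $\frac1N\sum_{n=1}^N\prod_jf_j(T_j^{n^{d_j}}x)$.
\end{thm}

Thus for two flows every pair $p_1,p_2>1$ is admissible. The bound $2$ in \eqref{eqn:range} does not grow with $k$: for $k\ge2$ equal exponents the condition is $p>k/2$.

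The averages in \cite{CDKR} were introduced as a model for
\begin{equation}\label{eqn:disc}
\frac1N\sum_{n=1}^Nf(S^nx)\,g(T^{n^2}x),
\end{equation}
where $S,T$ are commuting invertible measure-preserving transformations of $X$. Our second theorem concerns these.

\begin{thm}\label{thm:disc}
Let $p,q\in(1,\infty)$ and $1/r=1/p+1/q$. Suppose that
\[ \frac2p+\frac1q<2,\qquad\text{or}\qquad S=T\ \text{ and }\ \frac1p+\frac1q<\frac32. \]
Then for all $f\in\L^p(X)$ and $g\in\L^q(X)$ the averages \eqref{eqn:disc} converge a.e., and their maximal function has $\L^r$-norm $O(\|f\|_p\|g\|_q)$.
\end{thm}

In particular, one can take $f\in\L^2$ and $g\in\L^q$ for any $q>1$. The value $q=1$ is excluded by the theorem of Buczolich and Mauldin \cite{BM}, and for commuting transformations $p=1$ is excluded by Theorem~\ref{thm:cont}. We do not know whether Theorem~\ref{thm:disc} holds for all $p,q>1$.

For bounded functions, convergence of \eqref{eqn:cont} is known, and Frantzikinakis \cite{F} showed that it does not even require commutativity; see also \cite{HSX}. The difficulty is in the maximal inequality. Christ, Durcik, and Roos \cite{CDR} proved \eqref{eqn:max} for $(d_1,d_2)=(1,2)$ and $r\ge1$. When the two flows coincide, the problem is one-dimensional, and Li and Xiao \cite{LX} reached $r>1/2$.

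In discrete time, Krause, Mirek, and Tao \cite{KMT} proved convergence of \eqref{eqn:disc} for $S=T$, including some exponents outside of the duality range. That extension rests on $\ell^p$-improving inequalities, which for the squares stop at $1/p+1/q=4/3$; see \cite{HLY}. Kosz, Mirek, Peluse, Wan, and Wright \cite{KMPWW} treated commuting transformations and polynomials of distinct degrees in the duality range. For $S=T$, the range in Theorem~\ref{thm:disc} is the one obtained by Lacey \cite{L} for the bilinear maximal function with linear iterates.

The main point of the proofs concerns a single scale. There the integral of a double average counts incidences between a set of points and a set of curves. In continuous time, this count is abnormally large only if the two sets concentrate at some intermediate scale, and then the average has small support. The two effects cancel exactly at $r=1/2$. We count incidences by separating high and low frequencies, as in \cite{GSW}. To pass to many scales we adapt the bootstrapping argument of \cite{NSW,DR}, combined in discrete time with the circle method of \cite{B89,KMT,KMPWW}.

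\subsection{Notation}
We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, where $C$ may depend on the exponents, the degrees, and auxiliary parameters such as $\varepsilon$. We put $e(u)=e^{2\pi iu}$. The Hardy--Littlewood maximal operators in the first and second variable of $\R^2$ or $\Z^2$ are $M_1$ and $M_2$. We fix a smooth even function $\eta$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$.

An operator is \emph{bounded at} $\theta=(1/p,1/q)$ if it maps $\L^p\times\L^q$ to $\L^r$, where $1/r=1/p+1/q$. We put $o=(1/2,1/2)$. Interpolation means the bilinear Riesz--Thorin theorem, which allows $r<1$ \cite[Section 7.2]{G} and applies to maximal operators after linearization.

\section{Ergodic theory reductions}

The positive results will follow from two maximal inequalities. Let
\[ \Q_2=\{\theta\in(0,1)^2:2\theta_1+\theta_2<2\},\qquad \Q_1=\{\theta\in(0,1)^2:\theta_1+\theta_2<3/2\}. \]

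\begin{prop}\label{prop:contmax}
Let $a\ne b$ be positive integers and $1<p<\infty$. Then
\[ \Big\|\sup_{N>0}\frac1N\int_0^N|F(x+t^a,y)G(x,y+t^b)|\dd t\Big\|_{\L^{p/2}(\R^2)}\lesssim\|F\|_{\L^p(\R^2)}\|G\|_{\L^p(\R^2)}. \]
\end{prop}

\begin{prop}\label{prop:discmax}
The operator $\sup_N\frac1N\sum_{n=1}^N|F(x+n,y)G(x,y+n^2)|$ on $\Z^2$ is bounded at every point of $\Q_2$. The operator $\sup_N\frac1N\sum_{n=1}^N|F(x+n)G(x+n^2)|$ on $\Z$ is bounded at every point of $\Q_1$.
\end{prop}

Both pass to measure-preserving systems by Calder\'on's transference \cite{C}, whose proof works for $r<1$ too. One takes $N\le N_0$, applies the inequality to the restrictions of the two functions to a large box in the orbit of $x$, raises it to the power $r$, and integrates in $x$ using H\"older's inequality with exponents $p/r$ and $q/r$.

\begin{proof}[Proof of Theorem \ref{thm:disc}]
For bounded $f,g$ the averages converge a.e.\@ by \cite{KMPWW}. The transferred Proposition~\ref{prop:discmax} extends this to $\L^p\times\L^q$.
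\end{proof}

\begin{proof}[Proof of the positive part of Theorem \ref{thm:cont}]
We first prove \eqref{eqn:max}. Normalize $\|f_j\|_{p_j}=1$. The polytope $\{v\in[0,1]^k:\sum_jv_j\le2\}$ is the convex hull of the indicator vectors of the sets $J$ with $|J|\le2$. Hence there are $s\in(0,1)$ and weights $w_J\ge0$ with sum $1$ such that $1/p_j=s\sum_{J\ni j}w_J$. For finite $p_j$ put $g_j=|f_j|^{sp_j}\in\L^{1/s}$. H\"older's inequality in $t$ gives
\[ \sup_N|A_N(f_1,\dots,f_k)|\le\prod_{J:\,w_J>0}\Big(\sup_N\frac1N\int_0^N\prod_{j\in J}g_j\big(T_j^{t^{d_j}}x\big)\dd t\Big)^{w_J}. \]
The supremum belonging to $J$ has bounded norm in $\L^{1/(s|J|)}$. For $|J|=2$ this is Proposition~\ref{prop:contmax}. For $|J|=1$ the supremum is dominated by the usual ergodic maximal function, because the image of $\textup{d}t$ under $t\mapsto t^d$ has a nonincreasing density. Since $\sum_Jw_Js|J|=1/r$, H\"older's inequality in $x$ gives \eqref{eqn:max}.

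The only exponents in \eqref{eqn:range} not covered by \eqref{eqn:max} have one $p_j=1$ and all others infinite. For these the maximal ergodic theorem gives a weak-type substitute. It is therefore enough to prove convergence for bounded $f_j$, and we may approximate these in $\L^{2k}$. We recall the short argument, whose idea is from \cite{F}.

Use induction on $k$. The contribution of $\E(f_k|\mathcal I_k)$ factors out of the average. By the mean ergodic theorem, $f_k-\E(f_k|\mathcal I_k)$ is a limit of the functions $f_k-\frac1M\int_0^Mf_k\circ T_k^s\dd s$. Along each $T_k$-orbit, such a function is the derivative of a bounded function $u$. Averaging over short time intervals, we may assume that $f_j$ is Lipschitz along $T_j$-orbits for $j<k$. Then $w(t)=\prod_{j<k}f_j(T_j^{t^{d_j}}x)$ is bounded and $w'(t)=O(t^{d_k-2})$ for $t\ge1$. Integration by parts gives $\int_1^Nu'(t^{d_k})w(t)\dd t=O(1+\log N)$, which completes the induction.
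\end{proof}

\section{Harmonic analysis reductions}

Fix a smooth $\psi\ge0$ with integral $1$, supported in $[1/2,4]$ and positive on $[1,2]$. For $j\in\Z$ and $N\in\{1,2,4,\dots\}$ define
\begin{align*}
B_j(F,G)(x,y)&:=\int_1^2F(x+2^{ja}t^a,y)\,G(x,y+2^{jb}t^b)\dd t,\\
\A_N(F,G)(x,y)&:=\frac1N\sum_n\psi(n/N)\,F(x+n,y)\,G(x,y+n^2),
\end{align*}
and define $\A_N$ on $\Z$ analogously. It suffices to bound $\sup_j|B_j|$ and $\sup_N|\A_N|$. The following single-scale estimates are proved in the next section.

\begin{prop}\label{prop:contsingle}
$B_0$ is bounded at every point of $\Q_0:=\{(v,v):0<v<1\}$.
\end{prop}

\begin{prop}\label{prop:discsingle}
The operators $\A_N$ are bounded, uniformly in $N$, at every point of $\Q_2$ on $\Z^2$ and at every point of $\Q_1$ on $\Z$.
\end{prop}

By scaling, all $B_j$ have the same norm. The next lemma is stated for $B_j$, but it only uses positivity and applies equally to $\A_N$.

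\begin{lemma}\label{lem:boot}
Let $\theta^0,\theta^1\in(0,1)^2$. Suppose that $\sup_j|B_j|$ is bounded at $\theta^0$ and that the $B_j$ are uniformly bounded at $\theta^1$. If $(1/p,1/q)=(\theta^0+\theta^1)/2$, then
\[ \Big\|\sup_j|B_j(F_j,G_j)|\Big\|_r\lesssim\Big\|\Big(\sum_j|F_j|^2\Big)^{1/2}\Big\|_p\,\Big\|\Big(\sum_j|G_j|^2\Big)^{1/2}\Big\|_q. \]
\end{lemma}

\begin{proof}
Let $p_i,q_i,r_i$ be the exponents belonging to $\theta^i$, and normalize both norms on the right to be $1$. Put $H=(\sum_j|F_j|^2)^{1/2}$, $F^*=H^{p/p_0}$, and $F_j^*=|F_j|^2/F^*$, with $0/0=0$. Then $\|F^*\|_{p_0}=1$ and $\sum_jF_j^*=H^{p/p_1}$, so $\sum_j\|F_j^*\|_{p_1}^{p_1}\le1$. Define $G^*,G_j^*$ in the same way. By the Cauchy--Schwarz inequality,
\[ \sup_j|B_j(F_j,G_j)|^2\le\sup_jB_j(F^*,G^*)\cdot\Big(\sum_jB_j(F_j^*,G_j^*)^{r_1}\Big)^{1/r_1}. \]
The first factor is bounded in $\L^{r_0}$. The second is bounded in $\L^{r_1}$, since $\sum_j\|F_j^*\|_{p_1}^{r_1}\|G_j^*\|_{q_1}^{r_1}\le1$. H\"older's inequality finishes the proof.
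\end{proof}

Let $\Q$ be the relevant one of $\Q_0,\Q_1,\Q_2$, and let $\mathcal G\subseteq\Q$ be the set where the maximal operator is bounded. It is convex by interpolation. It contains $(1/4,1/4)$ by the Cauchy--Schwarz inequality and the maximal theorems of Hardy--Littlewood and Bourgain \cite{B89}. We will show that
\begin{equation}\label{eqn:step}
\theta^0\in\mathcal G,\quad\theta^1\in\Q,\quad0<s<1\quad\Longrightarrow\quad\theta^*:=(1-s)\frac{\theta^0+\theta^1}2+so\in\mathcal G.
\end{equation}
Letting $s\to0$ and iterating, we then find that $\mathcal G$ is dense in $\Q$. Since $\mathcal G$ is convex and $\Q$ is relatively open, $\mathcal G=\Q$.

The gain at the point $o$ comes from the following known inequalities. Let $\Sigma_R\subset\R/\Z$ be the set of fractions with denominator at most $R$.

\begin{thm}[\cite{CDR,KMPWW}]\label{thm:weyl}
There is $c>0$ such that the following hold for all $R\ge1$.

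\textup{(i)} If $\widehat F$ vanishes for $|\xi_1|\le R$, or $\widehat G$ vanishes for $|\xi_2|\le R$, then $\|B_0(F,G)\|_1\lesssim R^{-c}\|F\|_2\|G\|_2$.

\textup{(ii)} If $\widehat F$ vanishes for $\xi_1\in\Sigma_R+[-R/N,R/N]$, or $\widehat G$ vanishes for $\xi_2\in\Sigma_R+[-R/N^2,R/N^2]$, then on $\Z^2$ we have $\|\A_N(F,G)\|_1\lesssim(R^{-c}+N^{-c})\|F\|_2\|G\|_2$.
\end{thm}

Part (i) is from \cite{CDR} for $(a,b)=(1,2)$, and in general is the rescaled Sobolev smoothing inequality of \cite{KMPWW}. Part (ii) is the multilinear Weyl inequality of \cite{KMPWW}; the weight $\psi$ is inserted by summation by parts.

\begin{proof}[Proof of Proposition \ref{prop:contmax}]
We prove \eqref{eqn:step}, and may take $F,G$ to be Schwartz functions. Write $F=\sum_{l\ge0}F_{j,l}$, where $F_{j,0}$ is obtained from $F$ by the multiplier $\eta(2^{ja}\xi_1)$, and $F_{j,l}$ for $l\ge1$ is the Littlewood--Paley piece with $|\xi_1|\sim2^{l-ja}$. Decompose $G$ likewise in $\xi_2$, with $b$ in place of $a$. For $t\in[1,2]$ we have $|F_{j,0}(x+2^{ja}t^a,y)|\lesssim M_1F(x,y)$, and similarly for $G_{j,0}$. Hence
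\[ \sup_j|B_j(F,G)|\lesssim M_1F\cdot M_2G+\sum_{l,m\ge1}\sup_j|B_j(F_{j,l},G_{j,m})|. \]
The first term is bounded on all of $(0,1)^2$. The term indexed by $l,m$ has norm $O(2^{-c\max(l,m)})$ at $o$: replace the supremum by a sum, rescale Theorem~\ref{thm:weyl}(i), and use Plancherel's theorem. It has norm $O(1)$ at $(\theta^0+\theta^1)/2$, by Lemma~\ref{lem:boot} and the Littlewood--Paley inequality. So its norm at $\theta^*$ decays geometrically, and we can sum.
\end{proof}

In discrete time we need the Ionescu--Wainger theorem for canonical fractions. Let $\Pi_R[m]$ be the multiplier operator on $\Z$ with symbol $\sum_{\alpha\in\Sigma_R}m(\xi-\alpha)$.

\begin{thm}[\cite{KMPWW,KMSZ}]\label{thm:IW}
Let $1<p<\infty$ and $\varepsilon>0$, and put $\lambda_R=c_0\exp(-R^\varepsilon)$ with $c_0=c_0(p,\varepsilon)$ small enough.

\textup{(i)} The operator $f\mapsto\sup_\lambda|\Pi_R[\eta(\cdot/\lambda)]f|$, with $\lambda\le\lambda_R$ dyadic, has norm $O(R^\varepsilon)$ on $\ell^p(\Z)$.

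\textup{(ii)} Let $m_1,m_2,\dots$ be supported in $[-2\lambda_R,2\lambda_R]$. Suppose that the square function with these symbols has norm $O_u(K)$ on $\L^u(\R)$ for each $1<u<\infty$. Then $f\mapsto(\sum_j|\Pi_R[m_j]f|^2)^{1/2}$ has norm $O(R^\varepsilon K)$ on $\ell^p(\Z)$.
\end{thm}

\begin{proof}[Proof of Proposition \ref{prop:discmax}]
We prove \eqref{eqn:step}, writing $\theta=(\theta^0+\theta^1)/2$. We argue on $\Z^2$. The estimates at $o$ obtained below transfer to the action $x\mapsto x+u+v$ of $\Z^2$ on $\Z$, and the rest of the proof is the same on $\Z$.

Let $R$ range over powers of $2$. Multipliers act on $F$ in the first variable and on $G$ in the second. Put
\[ F_{N,R}=\Pi_R[\eta(N\cdot/R)]F,\qquad G_{N,R}=\Pi_R[\eta(N^2\cdot/R)]G,\qquad\mathcal T_{N,R}=\A_N(F_{N,R},G_{N,R}). \]
Choose $C$ large in terms of $s$, and then $\varepsilon$ small in terms of $s$ and $C$. Let $R(N)$ be the largest power of $2$ not exceeding $(\log N)^C$. By Proposition~\ref{prop:discsingle} we may discard finitely many $N$. We may thus assume that $R\le R(N)$ implies $N\ge R^{20}$ and $R/N\le\lambda_R$.

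The operator $\A_N-\mathcal T_{N,R(N)}$ has norm $O(R(N)^{-c})$ at $o$ by Theorem~\ref{thm:weyl}. It has norm $O(R(N)^{2\varepsilon})$ at $\theta$ by Proposition~\ref{prop:discsingle} and Theorem~\ref{thm:IW}. Its norm at $\theta^*$ is therefore $O((\log N)^{-csC/2})$, so these operators can be summed over dyadic $N$. Also $\mathcal T_{N,1}=O(M_1F\cdot M_2G)$. It remains to sum over $R\ge2$ the operators
\[ \mathcal D_R:=\sup_{N:\,R(N)\ge R}|\mathcal T_{N,R}-\mathcal T_{N,R/2}|. \]
By interpolation, it suffices to show that
\begin{equation}\label{eqn:two}
\mathcal D_R\text{ has norm }O(R^{3\varepsilon})\text{ at }\theta\text{ and norm }O(R^{-c/2})\text{ at }o.
\end{equation}
Here and below we assume, as we may, that $c\le1$.

\smallskip
\emph{An approximation.} Fix $R$ and put $L=R^{10}$, so that $N\ge L^2$. Let $\omega_i(\zeta)=\int\psi(t)e(\zeta t^i)\dd t$ for $i=1,2$; these are Schwartz functions. For $R'\in\{R/2,R\}$ define
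\[ F^\flat=\Pi_{R'}[\eta(LN\cdot)]F,\qquad F^\sharp=F_{N,R'}-F^\flat,\qquad F^\circ=\Pi_{R'}[\omega_1(N\cdot)\eta(N\cdot/R)]F. \]
Define $G^\flat,G^\sharp,G^\circ$ likewise, with $N^2$ and $\omega_2$ in place of $N$ and $\omega_1$. We claim that
\begin{equation}\label{eqn:model}
\mathcal T_{N,R'}=\A_N(F^\sharp,G^\sharp)+\A_L(F^\flat,G^\circ)+\A_L(F^\circ,G^\flat)-\A_L(F^\flat,G^\flat)+O(R^{-1}M_1F\cdot M_2G).
\end{equation}

Each of $F_{N,R'},F^\flat,F^\circ$ is a sum over $\alpha\in\Sigma_{R'}$ of pieces $F_\alpha$ with symbols $m(\xi-\alpha)$. For real $u$, let $F_\alpha[u]$ have symbol $m(\xi-\alpha)e(u(\xi-\alpha))$. Then $F_\alpha(x+n,y)=e(\alpha n)F_\alpha[n](x,y)$. For $|u|\le4N$, inspection of the kernels gives
\begin{equation}\label{eqn:envelope}
|F_\alpha[u]|\lesssim R\,M_1F,\qquad|\partial_uF_\alpha[u]|\lesssim R^2N^{-1}M_1F.
\end{equation}
For pieces of $F^\flat$ the last bound improves to $(LN)^{-1}M_1F$. The same holds for $G$, with $N^2$ in place of $N$ and $|u|\le16N^2$.

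The sequence $e(\alpha n+\alpha'n^2)$ has period at most $R^2$; let $\mathfrak S$ be its mean. Up to errors $O(R^4L^{-1}M_1F\cdot M_2G)$, we get
\[ \A_N(F_\alpha,G_{\alpha'})=\mathfrak S\int\psi(t)F_\alpha[Nt]\,G_{\alpha'}[N^2t^2]\dd t,\qquad\A_L(F_\alpha,G_{\alpha'})=\mathfrak S\,F_\alpha G_{\alpha'}. \]
A piece of $F^\flat$ or $G^\flat$ can be taken out of the integral with the same error. Integrating a piece of $F_{N,R'}$ or $G_{N,R'}$ then gives the corresponding piece of $F^\circ$ or $G^\circ$. For $R'=R/2$ this involves enlarging the cutoff $\eta$, which is harmless because $\omega_i$ decays rapidly. Now write
\[ \mathcal T_{N,R'}=\A_N(F^\sharp,G^\sharp)+\A_N(F^\flat,G_{N,R'})+\A_N(F_{N,R'},G^\flat)-\A_N(F^\flat,G^\flat) \]
and sum over the at most $R^4$ pairs $(\alpha,\alpha')$. This proves \eqref{eqn:model}.

\smallskip
\emph{The bound at $\theta$.} The symbols of $F^\sharp$ and $F^\circ-F^\flat$ come from square functions on $\R$ of norm $O(\log L)$. By Theorem~\ref{thm:IW}, the functions $\sup_N|F^\flat|$, $\sup_N|F^\circ|$, and $(\sum_N|F^\sharp|^2)^{1/2}$ have norm $O(R^\varepsilon\log L)\|F\|_p$ in $\ell^p$, and similarly for $G$. Lemma~\ref{lem:boot} handles the first term in \eqref{eqn:model}. In the next three terms the positive operator $\A_L$ does not depend on $N$. We move the suprema inside it and apply Proposition~\ref{prop:discsingle}.

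\smallskip
\emph{The bound at $o$.} Subtract the two versions of \eqref{eqn:model}. The difference of the two versions of $F^\sharp$, or of $G^\sharp$, satisfies the hypothesis of Theorem~\ref{thm:weyl}(ii) with parameter $R/2$. Moreover $\sum_N\|F^\sharp\|_2^2\lesssim\log L\,\|F\|_2^2$, and likewise for $G$. Summing in $N$, we see that the first terms contribute $O(R^{-c}\log L)$.

We are left with six terms $\sup_N|\A_L(F_N,G_N)|$. In each, $F_N=\sum_\alpha F_{N,\alpha}$ and $G_N=\sum_{\alpha'}G_{N,\alpha'}$ consist of pieces of type $\flat$ or $\circ$, and one of the two sums runs only over $\Sigma_R\setminus\Sigma_{R/2}$. We estimate them by Bourgain's entropy argument \cite{B89}.

Tile $\Z^2$ by boxes $Q=I\times J$ with $|I|=L$ and $|J|=L^2$. For arrays $v=(v_\alpha(y))_{y\in J}$ and $w=(w_{\alpha'}(x))_{x\in I}$ indexed by the same fractions, put
\[ \|v\|^2=\frac1{|J|}\sum_{y,\alpha}|v_\alpha(y)|^2,\qquad\|w\|^2=\frac1{|I|}\sum_{x,\alpha'}|w_{\alpha'}(x)|^2. \]
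Let $\Gamma(v,w)$ be the restriction to $Q$ of $\A_L$ applied to $\sum_\alpha v_\alpha(y)e(\alpha x)$ and $\sum_{\alpha'}w_{\alpha'}(x)e(\alpha'y)$. Then
\begin{equation}\label{eqn:local}
\frac1{|Q|}\sum_Q|\Gamma(v,w)|\lesssim R^{-c}\|v\|\|w\|,\qquad\sup_Q|\Gamma(v,w)|\lesssim L^2\|v\|\|w\|.
\end{equation}
The second bound follows from the Cauchy--Schwarz inequality. For the first, cut the two trigonometric polynomials off smoothly to large fixed dilates of $I$ and $J$, respectively. The fractions are $R^{-2}$-separated, so the resulting functions have $\ell^2$-norms $O(|Q|^{1/2}\|v\|)$ and $O(|Q|^{1/2}\|w\|)$. Up to a relative error $O(R^{-10})$ in $\ell^2$, one of them satisfies the hypothesis of Theorem~\ref{thm:weyl}(ii) at scale $L$ with parameter $R/2$.

Choose $(x_0,y_0)\in Q$. Let $v_N$ and $w_N$ have entries $e(-\alpha x_0)F_{N,\alpha}(x_0,y)$ and $e(-\alpha'y_0)G_{N,\alpha'}(x,y_0)$. By \eqref{eqn:envelope}, on $Q$ we have
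\[ \A_L(F_N,G_N)=\Gamma(v_N,w_N)+O(R^{-1}M_1F\cdot M_2G). \]
Fix $\varrho>2$ close to $2$. Let $V_Q$ be the $\varrho$-variation of the sequence $(v_N)$ plus its supremum norm, and define $W_Q$ likewise from $(w_N)$. Apply L\'epingle's inequality for smooth averages \cite{B89,JSW} to each $F_{N,\alpha}$. Minkowski's inequality and the disjointness of the spectra for different $\alpha$ then give, for suitable choices of $x_0,y_0$ in each box,
\begin{equation}\label{eqn:lep}
\sum_Q|Q|V_Q^2\lesssim\|F\|_2^2,\qquad\sum_Q|Q|W_Q^2\lesssim\|G\|_2^2.
\end{equation}

Take $h$ with $2^h=L^3$. For $1\le i\le h$, the set $\{v_N\}$ contains a $2^{-i}V_Q$-net of size $O(2^{i\varrho})$; for $i=0$ use the net $\{0\}$. Link each point of a net to a nearest point of the preceding one, and regard the link as the difference $\Delta$ of these points. Then every $v_N$ is within $2^{-h}V_Q$ of a sum of $h$ links, and $\sum_\Delta\|\Delta\|^2\lesssim h2^{h(\varrho-2)}V_Q^2$. Construct links $\Delta'$ for $(w_N)$ in the same way. The second bound in \eqref{eqn:local} gives
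\[ \sup_N|\Gamma(v_N,w_N)|\lesssim h\Big(\sum_{\Delta,\Delta'}|\Gamma(\Delta,\Delta')|^2\Big)^{1/2}+L^{-1}V_QW_Q. \]
By Khintchine's inequality for two independent families of signs and the first bound in \eqref{eqn:local}, the mean of this over $Q$ is
\[ \lesssim\big(R^{-c}h^22^{h(\varrho-2)}+L^{-1}\big)V_QW_Q\lesssim R^{-c/2}V_QW_Q. \]
Summing over $Q$ with \eqref{eqn:lep} completes the proof of \eqref{eqn:two}.
\end{proof}

\section{Single-scale estimates}

At a single scale the operators are local. Since $1/r=1/p+1/q$, H\"older's inequality lets us sum estimates over translates of a box. We may therefore assume that the functions are nonnegative and supported in a square of size $O(1)$ in the case of $B_0$, and in a box of size $O(N)\times O(N^2)$ in the case of $\A_N$.

\begin{proof}[Proof of Proposition \ref{prop:contsingle}]
For $r\ge1$ use the inequalities of Minkowski and H\"older. Let $1/2<r<1$ and $p=2r$. It suffices to find $\sigma>0$ such that, for subsets $U,V$ of the square,
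\begin{equation}\label{eqn:sets}
\int B_0(\1_U,\1_V)^r\lesssim(|U||V|)^{1/2+\sigma}.
\end{equation}
Indeed, if $\|F\|_p=1$, then $F\le\sum_{i\ge0}2^i\1_{U_i}$ with $|U_i|\lesssim2^{-ip}$, and similarly for $G$. Since $r$-th powers are subadditive, \eqref{eqn:sets} gives $\int B_0(F,G)^r\lesssim\sum_{i,i'}2^{-(i+i')p\sigma}\lesssim1$.

We may assume that $m=|U||V|$ is small and positive. Fix a large integer $n$. Choose $\delta\sim m^4$ so that the numbers $\rho_i=\delta^{i/n}$, $0\le i\le n$, are powers of $2$. Call a set \emph{uniform} if, for each $1\le i\le n$, all dyadic $\rho_i$-squares that meet it contain the same measure of it, up to a factor of $2$.

Discard from $U$ the $\delta$-squares in which it has density less than $\delta$. Sort the remaining $\delta$-squares by the dyadic size of the measure of $U$ in them. Within each class sort the $\rho_{n-1}$-squares in the same way, and continue. Each step moves whole squares, so it preserves uniformity at finer scales. This splits $U$ into $O(\log^n(1/\delta))$ uniform sets and a remainder of measure $O(\delta)$. Do the same for $V$. The remainders contribute $O(\delta^r)$ to \eqref{eqn:sets}.

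Let $U',V'$ be a pair of uniform pieces, and let $U^i,V^i$ be the unions of the $\rho_i$-squares meeting them. Put
\[ m'=|U'||V'|,\qquad\Phi=\min_{1\le i\le n}\frac{|U^i||V^i|}{\rho_i},\qquad D=\delta^{-1/(2n)}, \]
and let the minimum be attained at $i=l$. Since $|U^l||V^l|\ge\max(\rho_l^4,m')$, we have $\Phi\ge(m')^{3/4}$.

The curve $(-t^a,t^b)$, $1\le t\le2$, has nonvanishing curvature. By Plancherel's theorem and van der Corput's lemma,
\begin{equation}\label{eqn:incid}
\int B_0(F,G)\lesssim\int(1+|\xi|)^{-1/2}|\widehat F(\xi)||\widehat G(\xi)|\dd\xi.
\end{equation}
Averages of $\1_{U'}$ over discs of radius $\rho_i/100$ are $O(|U'|/|U^i|)$, by uniformity. Hence
\[ \int_{|\xi|\le1/\rho_i}|\widehat{\1_{U'}}|^2\lesssim\frac{|U'|^2}{|U^i|}, \]
and similarly for $V'$. Split the integral in \eqref{eqn:incid} at the radii $1/\rho_i$, $1\le i\le n$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eqn:mass}
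\int B_0(\1_{U'},\1_{V'})\lesssim\sum_{i=1}^n\rho_{i-1}^{1/2}\frac{m'}{(|U^i||V^i|)^{1/2}}+\delta^{1/2}\lesssim Dm'\Phi^{-1/2}+\delta^{1/2}.
\end{equation}

The same argument applies to arbitrary translates of $U^l$ and $V^l$, using only the radii with $i\le l$. The region $|\xi|>1/\rho_l$ now contributes $(\rho_l|U^l||V^l|)^{1/2}=\rho_l\Phi^{1/2}$. Let $U^*,V^*$ be the $\rho_l$-neighborhoods of $U^l,V^l$, each of which is covered by $O(1)$ translates. We obtain
\[ \int B_0(\1_{U^*},\1_{V^*})\lesssim D|U^l||V^l|\Phi^{-1/2}=D\rho_l\Phi^{1/2}. \]
Wherever $B_0(\1_{U'},\1_{V'})>0$, we have $B_0(\1_{U^*},\1_{V^*})\gtrsim\rho_l$. Therefore
\begin{equation}\label{eqn:supp}
|\{B_0(\1_{U'},\1_{V'})>0\}|\lesssim\min(1,D\Phi^{1/2}).
\end{equation}
By H\"older's inequality, \eqref{eqn:mass}, \eqref{eqn:supp}, and the lower bound for $\Phi$,
\[ \int B_0(\1_{U'},\1_{V'})^r\lesssim D(m')^r\Phi^{1/2-r}+\delta^{r/2}\lesssim m^{-2/n}\,m^{1/2+(r-1/2)/4}. \]
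Summing over the pieces and taking $n$ large proves \eqref{eqn:sets}.
\end{proof}

In discrete time the decay in \eqref{eqn:incid} is replaced by the following lemma, a variant of estimates in \cite{B93,HLY}. Put
\[ W(\xi)=\sup_{\xi'}\Big|\frac1N\sum_n\psi(n/N)e(\xi n^2+\xi'n)\Big|^2. \]

\begin{lemma}\label{lem:arith}
Let $0<\beta\le1$, and let $U\subset\Z$ have diameter $O(N^2)$ and $O(\beta N^2)$ elements. Then for every $\varepsilon>0$,
\[ \int_0^1W(\xi)|\widehat{\1_U}(\xi)|^2\dd\xi\lesssim\beta^{-\varepsilon}(\beta^2+\beta/N)N^2. \]
\end{lemma}

\begin{proof}
By Dirichlet's theorem, write each $\xi$ as $\alpha+\zeta$, where $\alpha$ has reduced denominator $h\le N$ and $|\zeta|\le1/(hN)$. Weyl's bound \cite[Lemma 3.18]{B93} says that $W(\xi)\lesssim h^{-1}(1+N^2|\zeta|)^{-1}$. Split into dyadic regions $h\sim H$ and $1+N^2|\zeta|\sim K$. By Plancherel's theorem, the regions with $HK\ge1/\beta$ contribute $O(\beta^2N^2)$ in total.

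There are $O(\log^2(2/\beta))$ other regions. Majorize the indicator function of one of them by $\sum_{h\le2H}\sum_{i\bmod h}\phi(N^2(\xi-i/h)/K)$, with a suitable Schwartz function $\phi\ge0$. The $v$-th Fourier coefficient of this majorant is $O(HKN^{-2}\tau_H(v))$, where $\tau_H(v)$ counts the divisors of $v$ not exceeding $2H$. So the region contributes
\[ \lesssim N^{-2}\sum_{u,u'\in U}\tau_H(u-u'). \]
The diagonal gives $O(\beta H)=O(\beta N)$. For each positive integer $s$ and every $\varepsilon'>0$, the divisor bound gives
\[ \sum_{0<|v|\lesssim N^2}\tau_H(v)^s\lesssim N^2\sum_{h_1,\dots,h_s\le2H}\frac1{\operatorname{lcm}(h_1,\dots,h_s)}\lesssim N^2H^{\varepsilon'}. \]
By H\"older's inequality in $u'$, the off-diagonal terms give $O(\beta^{2-1/s}H^{\varepsilon'}N^2)$. Since $H\le1/\beta$, it remains to take $s$ large and $\varepsilon'$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:discsingle}]
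We start with $\Z^2$. By interpolation with the trivial bounds in the duality range, it suffices to treat $p=2$ and $1<q<2$, so that $2/3<r<1$. Use the measure $N^{-3}\sum_{x,y}$, and normalize $\|F\|_2=\|G\|_q=1$. Put $m(x)=(N^{-2}\sum_yG(x,y)^q)^{1/q}$. Then $\int m^q\lesssim1$ over the box, and
\[ G\le m\sum_{i\ge0}2^i\1_{U_i}, \]
where each column of $U_i$ has $O(\beta N^2)$ elements, with $\beta=2^{-iq}$. In particular, $U_i$ is empty unless $\beta\gtrsim N^{-2}$.

Let $H_i=\A_N(F,m^{q/2}\1_{U_i})$. Its integral is the pairing of $F$ with an average of $m^{q/2}\1_{U_i}$ along $(-n,n^2)$, whose multiplier is at most $W(\xi_2)^{1/2}$ in absolute value. Plancherel's theorem and Lemma~\ref{lem:arith}, applied to each column, give
\[ \int H_i\lesssim\beta^{-\varepsilon}\big(\beta+(\beta/N)^{1/2}\big). \]
In each column, $H_i$ is supported on $O(\min(1,N\beta)N^2)$ points. We have $\A_N(F,m\1_{U_i})=m^{1-q/2}H_i$ and $(1-q/2)r/(1-r)=q$. Also $2^{ir}=\beta^{r/2-1}$. Hence H\"older's inequality gives
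\[ 2^{ir}\int\A_N(F,m\1_{U_i})^r\lesssim\beta^{r/2-1-\varepsilon}\big(\beta+(\beta/N)^{1/2}\big)^r\min(1,N\beta)^{1-r}. \]
Put $\gamma=3r/2-1>0$. The right side is $O(\beta^{\gamma-\varepsilon})$ if $\beta\ge1/N$. Otherwise it is $O(\beta^{-\varepsilon}N^{-\gamma})=O(\beta^{\gamma/2-\varepsilon})$. For small $\varepsilon$ we can sum in $i$.

On $\Z$ we localize to an interval of length $O(N^2)$ and repeat this argument with a single column. The integral of $\A_N(F,G)$ is now the pairing of $F$ with an average of $G$ along $n^2-n$. Lemma~\ref{lem:arith} and the support bound therefore apply to either function. This gives the exponents $(2,q)$ and $(q,2)$ for $1<q<2$, and interpolation gives all of $\Q_1$.
\end{proof}

\section{Counterexamples}

We use a standard form of Besicovitch's construction; compare \cite{K}.

\begin{lemma}\label{lem:bes}
Let $C\ge1$, $n\ge2$, and $M=2^n$. There are real numbers $b_0,\dots,b_{M-1}$ such that, for every $|s|\le C$, the $C$-neighborhood of $\{b_m+ms:0\le m<M\}$ has measure $O(CM/n)$.
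\end{lemma}

\begin{proof}
Put $s_i=-C+4Ci/n$. For $m=\sum_{i=1}^n\epsilon_i2^{n-i}$ with $\epsilon_i\in\{0,1\}$, let $b_m=-\sum_i\epsilon_i2^{n-i}s_i$. Then $b_m+ms=\sum_i\epsilon_i2^{n-i}(s-s_i)$. Choose $0\le j\le n/2$ with $|s-s_j|\le4C/n$. The sum over $i\le j$ takes at most $2^j$ values, and the sum over $i>j$ is $O(C2^{n-j}/n)$. The measure is therefore $O(CM/n+C2^{n/2})$.
\end{proof}

\begin{proof}[Proof of the negative part of Theorem \ref{thm:cont}]
Put $\theta_j=1/p_j$. An index can be dropped by taking $f_j=1$, and the order of the $d_j$ will play no role. So it suffices to treat two cases:
\[ \text{(I)}\ \ k=2,\ \theta_1=1,\ \theta_2>0;\qquad\qquad\text{(II)}\ \ \theta_j>0\text{ for all }j,\ \sum_j\theta_j\ge2. \]
A \emph{configuration} consists of a number $\lambda>0$, a finite union $\Omega\subset\R^k$ of disjoint compact boxes, and a continuous function $\tau\colon\Omega\to[1+\lambda,2-\lambda]$. With $e_j$ the standard basis vectors, put
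\[ E_j=\{x+t^{d_j}e_j:x\in\Omega,\ |t-\tau(x)|\le\lambda\},\qquad\alpha_j=|E_j|/|\Omega|. \]
We claim that for each large $n$ there is a configuration, lying in a fixed bounded set, with
\begin{equation}\label{eqn:config}
\alpha_j\lesssim1/n\ \text{ for all }j,\qquad\lambda\gtrsim n^{\min_j\theta_j}\prod_j\alpha_j^{\theta_j}.
\end{equation}
Take $b_m$ from Lemma~\ref{lem:bes}, with $C$ large in terms of the degrees, and then take $\rho>0$ sufficiently small in terms of $n$ and $C$. The constants in the expansions below then depend only on the degrees.

\smallskip
\emph{Case (I).} Let $\lambda=\rho$ and $\Omega=[-(5/3)^{d_1},-(4/3)^{d_1}]\times\bigcup_m[m\rho,(m+\frac12)\rho]$. On the $m$-th box put $\tau(x)=(\rho b_m-x_1)^{1/d_1}$. Write $\kappa=d_2/d_1$ and $w=\kappa(-x_1)^{\kappa-1}\sim1$. For $|t-\tau(x)|\le\rho$ we have
\[ x_1+t^{d_1}=\rho b_m+O(\rho),\qquad x_2+t^{d_2}=(-x_1)^\kappa+\rho w\big(b_m+m/w+O(1)\big). \]
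The first relation gives $|E_1|\lesssim M\rho^2$. The second and Lemma~\ref{lem:bes}, applied for each $x_1$, give $|E_2|\lesssim M\rho/n$. Since $|\Omega|\sim M\rho$, we get $\alpha_1\lesssim\lambda$ and $\alpha_2\lesssim1/n$, as required.

\smallskip
\emph{Case (II).} Let $\lambda=\rho^2$, $\gamma_j(t)=t^{d_j}$, and $t_m=3/2+m\rho$. Let $\Omega$ be the union of the disjoint cubes consisting of the points $x=-\gamma_1(t_m)e_1+\rho\xi$ with $\xi\in[0,1/2]^k$. On the $m$-th cube put
\[ \tau(x)=t_m-\rho\sum_{i=1}^k\frac{\xi_i}{\gamma_i'(t_m)}+\frac{\rho^2b_m}{\gamma_1'(t_m)}. \]
Let $|t-\tau(x)|\le\rho^2$. In the Taylor expansion of $x_j+\gamma_j(t)$ at $t_m$, the terms linear in $\xi_j$ cancel. So this quantity is within $O(\rho^2)$ of a function of $m$ and $(x_i)_{i\ne j}$, which gives $|E_j|\lesssim M\rho^{k+1}$. For $j=1$, put $h_i=\gamma_1'/\gamma_i'$ and $s=-\sum_{i\ge2}\xi_ih_i'(3/2)$. Then
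\begin{align*}
x_1+\gamma_1(t)&=-\rho\sum_{i\ge2}\xi_ih_i(t_m)+\rho^2b_m+O(\rho^2)\\
&=-\rho\sum_{i\ge2}\xi_ih_i(3/2)+\rho^2\big(b_m+ms+O(1)\big).
\end{align*}
Lemma~\ref{lem:bes}, applied for each $(x_2,\dots,x_k)$, improves the bound to $|E_1|\lesssim M\rho^{k+1}/n$. Since $|\Omega|\sim M\rho^k$, we get $\alpha_j\lesssim\rho$ and $\alpha_1\lesssim\rho/n$. As $\sum_j\theta_j\ge2$, this proves \eqref{eqn:config}.

\smallskip
\emph{The system.} For each $\nu\ge1$ choose a configuration with $\alpha_{j,\nu}\le2^{-\nu}$ and $\lambda_\nu\ge4^{k\nu}\prod_j\alpha_{j,\nu}^{\theta_j}$. Embed all of them in a fixed large torus $(\R/\ell\Z)^k$, with normalized measure $|\cdot|$. Choose an integer $N_\nu\ge1/\lambda_\nu$ so large that the $\nu^{\max_jd_j}/N_\nu$-neighborhood of each compact set $E_{j,\nu}$ has measure at most $2|E_{j,\nu}|$.

Let $X$ be the product, over all $\nu$, of $\lceil1/|\Omega_\nu|\rceil$ copies of the torus. On the copies at level $\nu$, let $T_j^s$ act by translation by $sN_\nu^{-d_j}e_j$. Let $X_{j,\nu}$ be the event that some coordinate at level $\nu$ lies in $E_{j,\nu}$, so that $\mu(X_{j,\nu})\le2\alpha_{j,\nu}$. Define
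\[ f_j=\sum_{\nu\ge1}(2^\nu\alpha_{j,\nu})^{-\theta_j}\1_{X_{j,\nu}}. \]
The $\nu$-th term has $\L^{p_j}$-norm $O(2^{-\nu\theta_j})$, so $f_j\in\L^{p_j}(X)$. The probability that $T_j^{t^{d_j}}x\in X_{j,\nu}$ for some $t\in[0,\nu]$ is $O(2^{-\nu})$. By the Borel--Cantelli lemma, almost surely only finitely many terms contribute on each bounded time interval. Hence all the averages are finite.

With probability at least $1-1/e$, some coordinate at level $\nu$ lies in $\Omega_\nu$. These events are independent, so almost surely infinitely many of them occur. When one does, there is a subinterval of $[N_\nu,2N_\nu]$ of length $2\lambda_\nu N_\nu$ on which
\[ \prod_jf_j\big(T_j^{t^{d_j}}x\big)\ge2^{-k\nu}\prod_j\alpha_{j,\nu}^{-\theta_j}\ge2^{k\nu}/\lambda_\nu. \]
This interval contains at least $\lambda_\nu N_\nu$ integers. Thus both the continuous and the discrete average of length $2N_\nu$ are at least $2^{k\nu-1}$.
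\end{proof}

\end{document}
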